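# The Fermi Glass in the Thermodynamic Limit: Interacting Electrons in Random Media at Exponentially Low Temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lattice fermions in a random medium are considered at positive density in dimension $d\ge2$. The Fermi energy lies in a region of Anderson localization, and the two-body interaction has small strength $U$. The Gibbs states are shown to have a thermodynamic limit, independent of boundary conditions and exponentially clustering, at all temperatures $T\ge\exp(-|U|^{-1/d}|\log|U||^{-18})$. Spin and both signs of the interaction are allowed. The exponent $1/d$ is optimal: at $T=\exp(-|U|^{-1/d-o(1)})$ a ferromagnetic phase can occur.

## 1. Introduction

Anderson [An] proposed that weakly interacting electrons whose Fermi level lies among localized states form a *Fermi glass*, an insulating counterpart of the Fermi liquid (see also [FA]). This is a statement about infinitely many particles at positive density, and little of it has been proved.

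Localization is known for a fixed number of particles [AW, CS] and in Hartree–Fock theory [Du, MS]. In one dimension there are results on the pieces model [KV], on quasi-periodic chains [Ma] and on spin chains [Im, EK, Bo]. In arbitrary dimension, Veniaminov [Ve] proved that the energy and the entropy per particle have thermodynamic limits, and asked more generally what becomes of the system in this limit. The present paper treats this question for equilibrium states.

Consider, as an example, the Anderson–Hubbard Hamiltonian
$$
H=\varepsilon\sum_{x\sim y}c_x^*c_y+\sum_x(V_x-\mu)\,n_x+U\sum_x n_{x\uparrow}n_{x\downarrow}.
$$
If $\mu$ lies in a spectral gap, perturbation theory in $U$ converges at all temperatures [DS]. An Anderson insulator has no gap, and the known convergence criteria [PS, BP, Ch] then require at least $T\gtrsim|U|$. This restriction has a physical origin. For $T\ll U$, localized levels within distance of order $U$ below $\mu$ become singly occupied and carry almost free spins [KMH], which the free gas does not have.

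Theorem 3.1 shows that the equilibrium state nevertheless stays unique and exponentially clustering down to
$$
T=\exp\big(-|U|^{-1/d+o(1)}\big).\tag{1.1}
$$
At fixed $U$, the bound on the correlation length is logarithmic in $1/T$. As far as we know, this is the first construction of an interacting Anderson insulator with $T\ll|U|$ in dimension $d\geq2$. It is an analogue of the constructions of Fermi liquids above the superconducting scale [DR, BGM].

The scale (1.1) is the true limit of such a theorem. The spins just mentioned lie at distance $U^{-1/d}$ from each other, and a dilute magnet is expected to order at a temperature exponentially small in this distance [KS]. Theorem 3.3 gives admissible interactions for which this happens.

The proof has three parts.

1. The fermions outside a sparse set of resonant clusters are integrated out by the tree expansion [Le, GM], with the determinant bound of [BP]. The clusters themselves are never expanded.
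2. The free energy is shown to be almost additive over clusters of any size. For this we take two copies of the system and gradually exchange them inside a surface surrounding a cluster. The rotation used is the familiar homotopy from the identity to the exchange of two copies. This step replaces the positivity available in classical systems.
3. The couplings between clusters are summed after averaging over the disorder, in the spirit of the work on Griffiths singularities [Be, FI, DKP]. We use the standard cancellation between two replicas (see, for example, [Kl]).

Nothing is proved here about uniqueness below the scale (1.1), in particular for ground states, or about real-time transport.

The model is introduced in Section 2 and the results are stated in Section 3. Section 4 contains the proof of the main theorem. The ferromagnetic examples are constructed in Section 5.

## 2. Model and Notations

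### 2.1. Interacting Fermions in a Random Medium

Let $d\ge2$ and let $|x|$ be the supremum norm on $\mathbb Z^d$. Each site carries $q$ internal states. The one-particle Hamiltonian, with the chemical potential subtracted, is a random self-adjoint operator $h=h_\omega$ on $\ell^2(\mathbb Z^d;\mathbb C^q)$. We assume that $\|h\|\le C_0$ and that the blocks $h(x,y)$ vanish for $|x-y|>1$. The restriction of $h$ to $X\subset\mathbb Z^d$ is $h_X$, and $G_X(z)=(h_X-z)^{-1}$.

The *Anderson model with spin* is the case
$$
q=2,\qquad h(x,x)=V_x-\mu,\qquad h(x,y)=\varepsilon\ \text{ for nearest neighbours},\tag{2.1}
$$
where the $V_x$ are bounded i.i.d. variables with a bounded density.

Let $\mathfrak A(X)$ be the algebra generated by the fermion operators $c^+_{x,i}=c^*_{x,i}$ and $c^-_{x,i}=c_{x,i}$ with $x\in X$. A *monomial* $M$ is a product of two or four of these, with creation operators on the left. An *interaction* is a formally self-adjoint sum $W=\sum_Mw_MM$. Its coefficients may depend on $U$ and, measurably, on $\omega$. For finite $X$ put
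$$
H_X=\sum_{x,y\in X}c_x^*h(x,y)c_y+U\sum_{\operatorname{supp}M\subset X}w_MM .
$$

### 2.2. Equilibrium States

Fix $\beta=1/T$ and let $\Lambda_b=[-b,b)^d\cap\mathbb Z^d$. The set $\mathcal G_b$ of *equilibrium states in $\Lambda_b$* consists of

- the Gibbs states of $H_X+H'$, where $X\supset\Lambda_b$ is finite and $H'\in\mathfrak A(X\setminus\Lambda_b)$ is any even self-adjoint operator;
- the even $\beta$-KMS states of the infinite system.

These sets decrease as $b$ grows.

## 3. Main Results

We make the following assumptions, with fixed constants $C_0,R_0,m,e_0>0$ and $s\in(0,1)$.

**Independence at a distance (IAD).** The operators $h_X$ and $h_Y$ are independent if $\operatorname{dist}(X,Y)>R_0$.

**Wegner estimate (W).** For finite $X$ and $t>0$,
$$\mathbb P\big(\operatorname{dist}(0,\operatorname{spec}h_X)\le t\big)\le C_0t|X|.$$

**Localization at the Fermi energy (Loc).** For finite $X$ and nonreal $z$ with $|\operatorname{Re}z|\le e_0$,
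$$\mathbb E\|G_X(x,y;z)\|^s\le C_0e^{-m|x-y|}.$$

**Exponentially decaying interaction (ED).**
$$\sup_x\sum_{M:\,x\in\operatorname{supp}M}|w_M|\,e^{m\operatorname{diam}\operatorname{supp}M}\le1.$$

For the model (2.1), **(IAD)** and **(W)** always hold. Condition **(Loc)** holds for every $\mu$ at large disorder [AM], and near the edges of the spectrum at any disorder [ASFH]. Extended states away from the Fermi energy are allowed. Since **(Loc)** concerns all finite sets, it excludes insulators with protected edge states.

Put
$$
L=\log\frac1{|U|},\qquad \beta_*(U)=\exp\big(|U|^{-1/d}L^{-18}\big),\qquad \xi=L\log\big(\beta+|U|^{-1}\big).
$$

**Theorem 3.1 (thermodynamic limit of the state).** *Assume* **(IAD)**, **(W)**, **(Loc)** *and* **(ED)**. *There are $U_0,C>0$, depending only on $d$, $q$ and the constants above, such that the following holds for $0<|U|\le U_0$ and $0<\beta\le\beta_*(U)$.*

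*(a) Almost surely there is exactly one even $\beta$-KMS state $\varphi_\omega$. Every sequence $\varphi_b\in\mathcal G_b$ converges to it on local observables as $b\to\infty$.*

*(b) For integers $1\le a\le b$ there are random variables $\Theta_{a,b}$ with*
$$
\mathbb E\,\Theta_{a,b}\le\exp\Big(C(1+a/\xi)^d-\frac b{C\xi}\Big)\tag{3.1}
$$
*such that, almost surely, for all $\varphi\in\mathcal G_b$, all $O\in\mathfrak A(\Lambda_a)$ and all $O'$ supported outside $\Lambda_b$,*
$$
|\varphi(OO')-\varphi_\omega(O)\varphi(O')|\le\Theta_{a,b}\|O\|\|O'\|.\tag{3.2}
$$

With $O'=1$, (3.2) bounds the influence of the boundary. With $\varphi=\varphi_\omega$, it bounds the correlations of arbitrary local observables. The origin plays no special role.

**Corollary 3.2 (absence of phase transitions).** *Let the conditions of Theorem 3.1 hold.*

*(a) Almost surely $\varphi_\omega$ is invariant under every automorphism that commutes with the dynamics and with fermion parity. In particular, the Anderson–Hubbard model has no magnetic, spin glass or superconducting order.*

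*(b) Suppose that $h$ is stationary, that $W$ is nonrandom and translation invariant, and that the assumptions hold uniformly for $\mu$ in an open interval $I$. Then the pressure is continuously differentiable on $(0,\beta_*(U))\times I$.*

The next theorem shows that the range of temperatures is essentially optimal. We write $\sigma_x=n_{x\uparrow}-n_{x\downarrow}$.

**Theorem 3.3 (ferromagnetic phase).** *Consider (2.1) with $\mu=0$ and $V_x$ uniform on $[-1,1]$. There are $\varepsilon_0,C>0$ such that, for small $U>0$, there are almost surely at least two even $\beta$-KMS states in each of the following cases.*

*(a) $\varepsilon=0$, $\log\beta\ge CU^{-1/d}$, and $W$ is a fixed positive multiple, satisfying* **(ED)**, *of*
$$\sum_xn_{x\uparrow}n_{x\downarrow}-\sum_{x\ne y}e^{-|x-y|}\sigma_x\sigma_y.$$

*(b) $|\varepsilon|\le\varepsilon_0$, $\log\beta\ge CU^{-1/d}L$, and $W$ is a suitable interaction depending on $\omega$ and $U$. It satisfies* **(ED)** *with a fixed rate, conserves the particle number and is invariant under time reversal.*

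**Remark 3.4.** For the strongly disordered model of Theorem 3.3, let $\beta_c(U)$ be the largest inverse temperature below which almost sure uniqueness holds for all admissible interactions. The two theorems give
$$
U^{-1/d}L^{-18}\le\log\beta_c(U)\le CU^{-1/d}L .
$$
We do not claim that the Hubbard interaction alone produces a transition.

## 4. Proofs

Constants $C$ depend only on $d$, $q$ and the constants in the assumptions. The coupling $U$ is small, and $o(1)$ refers to $U\to0$, uniformly in $\beta\le\beta_*(U)$. We use the scales
$$
\ell=\lceil C_1L\rceil,\qquad \delta=|U|\ell^{13d+6},\qquad N=\beta+|U|^{-1},\qquad r=\ell\,\lceil4\cdot3^{d+1}\log N\rceil,
$$
where $C_1$ is a large constant. Thus $r$ is comparable to $\xi$. The restriction on the temperature is used only through
$$
r^d\delta\le CL^{6-4d}=o(1).\tag{4.1}
$$

Fix $a$ and $b$. If $b<a+r$, part (b) of the theorem holds with $\Theta_{a,b}=2$. Otherwise we decrease $b$ by less than $r$, and so assume that it is a multiple of $r$.

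### 4.1. Active and Frozen Regions

The sets $\ell(n+[0,1)^d)$ with $n\in\mathbb Z^d$ are called *cubes*, and the sets $r(n+[0,1)^d)$ are called *blocks*. Two cubes, or two blocks, are *adjacent* if their indices $n$ are at distance one. A *patch* of a cube $Q$ is the union of $Q$ and some of the adjacent cubes. Let $\Gamma$ be the union of the boundaries of the two rectangles
$$\{\delta\le\pm\operatorname{Re}z\le C_0+1,\ |\operatorname{Im}z|\le1\}.$$

A cube is *resonant* if, for one of its patches $P$, either $\operatorname{dist}(0,\operatorname{spec}h_P)\le2\delta$ or
$$
\|G_P(x,y;z)\|>\delta^2\quad\text{for some }z\in\Gamma\cup[-\delta,\delta]\text{ and }|x-y|\ge\ell .\tag{4.2}
$$
It is *soft* if it is resonant or if $\operatorname{dist}(0,\operatorname{spec}h_P)\le\ell^{-d-1}$ for one of its patches.

**Lemma 4.1.** *A cube is resonant with probability at most $C\delta\ell^d$, and soft with probability at most $C/\ell$.*

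*Proof.* A cube has boundedly many patches, so **(W)** takes care of the conditions on the spectrum. Suppose that $\operatorname{dist}(0,\operatorname{spec}h_P)>2\delta$.

The part of $\Gamma$ outside the strip $|\operatorname{Re}z|\le\delta$ is at distance at least one from the spectrum. There the Combes–Thomas estimate excludes (4.2) if $C_1$ is large.

In the strip, $G_P$ has Lipschitz constant at most $\delta^{-2}$. Hence (4.2) implies $\|G_P(x,y;z)\|>\delta^2/2$ at one of $C\delta^{-4}$ fixed nonreal points. By **(Loc)** this has probability at most $C\ell^{2d}\delta^{-6}e^{-m\ell}$, which is less than $\delta$ if $C_1$ is large. ∎

The *active region* $A$ is the smallest union of cubes that contains $\Lambda_a$, the complement of $\Lambda_b$, all resonant cubes, and every soft cube adjacent to one of its cubes. The *frozen region* is $F=\mathbb Z^d\setminus A\subset\Lambda_b$. No cube of $F$ is resonant, and no cube of $F$ adjacent to $A$ is soft.

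Let $g$ be the covariance of the free gas in $F$. It is the $\beta$-antiperiodic function given by
$$
g(\tau)=e^{-\tau h_F}(1+e^{-\beta h_F})^{-1},\qquad0<\tau\le\beta .
$$
The norm $\|g(x,y;\tau)\|$ is symmetric in $x$ and $y$.

**Lemma 4.2.** *For $y\in F$,*
$$
\sum_{x\in F}e^{2|x-y|/\ell}\int_0^\beta\|g(x,y;\tau)\|\,d\tau\le
\begin{cases}\alpha:=C\ell^{d+1}/\delta&\text{always},\\ C\ell^{2d+1}&\text{if }\operatorname{dist}(y,A)=1.\end{cases}\tag{4.3}
$$

*Proof.* For a kernel $T$ write $\|T\|_*=\sup_y\sum_xe^{2|x-y|/\ell}\|T(x,y)\|$. This norm is submultiplicative. Let $P(y)$ be the union of the cube containing $y$ and the adjacent cubes of $F$. For $z\in\Gamma\cup[-\delta,\delta]$ put $\tilde G(x,y)=G_{P(y)}(x,y;z)$, extended by zero. Then
$$(h_F-z)\tilde G=1+R,$$
where $R(x,y)$ vanishes for $x\in P(y)$ and otherwise equals $\sum_{x'\in P(y)}h(x,x')G_{P(y)}(x',y;z)$. In the nonzero terms $|x'-y|\ge\ell$ and $|x-y|\le2\ell$. Therefore $\|R\|_*\le C\ell^d\delta^2\le1/2$. It follows that $h_F$ has no spectrum in $[-\delta,\delta]$, and that
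$$
G_F=\tilde G-G_FR,\qquad\|G_F\|_*\le2\|\tilde G\|_*.\tag{4.4}
$$
We have $\|\tilde G\|_*\le C\ell^d/(\delta+|\operatorname{Im}z|)$ on the two inner sides of $\Gamma$, and $\|\tilde G\|_*\le C\ell^d$ on the rest. Thus
$$
\int_\Gamma\|G_F(z)\|_*\frac{|dz|}{|\operatorname{Re}z|}\le C\ell^{d+1}/\delta.\tag{4.5}
$$

Let $\gamma_X(\tau)$ equal $e^{-\tau h_X}1(h_X>0)$ for $\tau>0$ and $-e^{-\tau h_X}1(h_X<0)$ for $\tau\le0$. Then $g(\tau)=\sum_{n\in\mathbb Z}(-1)^n\gamma_F(\tau+n\beta)$, so it suffices to bound the integral of $\|\gamma_F(x,y;\tau)\|$ over $\mathbb R$. Write $\gamma_F(\tau)$ as the Cauchy integral of $e^{-\tau z}G_F(z)$ over the right or left rectangle. Integration in $\tau$ produces $1/|\operatorname{Re}z|$, and (4.5) gives the first bound.

If $\operatorname{dist}(y,A)=1$, the cube of $y$ is not soft. Insert the identity (4.4) into the Cauchy integral. Its first term gives a column of $\gamma_{P(y)}(\tau)$, an operator of norm at most $\exp(-\ell^{-d-1}|\tau|)$. This contributes $C\ell^{2d+1}$. By (4.5), the second term contributes at most $C\ell^{2d+1}\delta$. ∎

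We now describe $A$ on the scale $r$. A block is *inner* if it equals or is adjacent to a block meeting $\Lambda_a$. It is *outer* if it equals or is adjacent to a block outside $\Lambda_b$. A block is *marked* if a self-avoiding chain of adjacent soft cubes starts in it and either has $r/\ell$ members, or has fewer and ends in a resonant cube.

**Lemma 4.3.** *Every block meeting $A$ is inner, outer or marked. There is $p=o(1)$ such that any $n$ given blocks are all marked with probability at most $p^n$.*

*Proof.* Consider a cube of $A$ that meets neither $\Lambda_a$ nor $\Lambda_b^c$. By minimality of $A$, it starts a self-avoiding soft chain whose last cube is resonant or adjacent to a cube meeting $\Lambda_a\cup\Lambda_b^c$. If its block is unmarked, the second alternative holds and the chain has fewer than $r/\ell$ members. The block is then inner or outer.

By **(IAD)**, cubes whose indices are congruent modulo 4 are soft independently. With $k=r/\ell$, Lemma 4.1 shows that a block is marked with probability at most
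$$
p_0=Cr^d\delta+k^d3^{dk}(C/\ell)^{k/4^d}.
$$
This is $o(1)$ by (4.1). A mark depends only on $h$ in the block and the adjacent blocks. Using residue classes modulo 4 again, we may take $p=p_0^{1/4^d}$. ∎

Two blocks are *close* if their indices are at distance at most two. Split the blocks meeting $A$ into connected components for this relation. The part of $A$ in one component is a *cluster*. One cluster, $B_\infty$, contains $\Lambda_b^c$. The others are finite, and $|B|$ denotes the number of blocks of a finite cluster $B$. Distinct clusters are at distance greater than $2r$.

### 4.2. Time-Ordered Polynomials

Let $\zeta=(x,i,\pm,\tau)$ with $\tau\in[0,\beta)$, and let $\psi(\zeta)=\psi^\pm_{x,i}(\tau)$ be anticommuting symbols, called *fields*. Denote by $\mathfrak B(X)$ the space of series
$$
f=\sum_{n\ge0}\int f_n(d\zeta_1\cdots d\zeta_n)\,\psi(\zeta_1)\cdots\psi(\zeta_n),\qquad\|f\|=\sum_n\|f_n\|_{\rm TV}<\infty .
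$$
Here the $f_n$ are antisymmetric complex measures and all sites lie in $X$. With the antisymmetrized tensor product, $\mathfrak B(X)$ is a Banach algebra whose even elements are central.

Let $H$ be an even Hamiltonian with partition function $Z_H$, and let $O$ be an operator. We define $\langle\psi(\zeta_1)\cdots\psi(\zeta_n)O\rangle_H$ as follows. Replace each field by $e^{\tau H}c^\pm_{x,i}e^{-\tau H}$. Order these factors by decreasing time, with creation operators first at equal times, and include the sign of the permutation. Put $O$ on the right and take the Gibbs expectation. Hölder's inequality for Schatten norms gives
$$
|\langle fO\rangle_H|\le\|f\|\|O\|.\tag{4.6}
$$
For a self-adjoint sum of monomials $V$, let $\hat V=\int_0^\beta V(\psi(\tau))\,d\tau$. The Dyson series reads
$$
Z_{H+V}\langle fO\rangle_{H+V}=Z_H\langle e^{-\hat V}fO\rangle_H.\tag{4.7}
$$
In particular, for a smooth family $V_\theta$,
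$$
\partial_\theta\log Z_{H+V_\theta}=-\beta\langle\partial_\theta V_\theta\rangle_{H+V_\theta}.\tag{4.8}
$$

Fix $\varphi\in\mathcal G_b$. Let $H^{\rm ext}$ be the part of its Hamiltonian supported outside $\Lambda_b$, including $H'$. In finite volume, all terms involving sites outside $X$ are omitted. Write $\langle\cdot\rangle_0$ for the expectation defined by $H^{\rm ext}$. It is the product of the normalized trace on $\mathfrak A(\Lambda_b)$ and an even exterior state. Consequently it factorizes over clusters, up to the sign of reordering, and each odd factor vanishes.

The same facts hold when $\varphi$ is an even KMS state. Every Hamiltonian below differs from $H^{\rm ext}$ by a bounded even operator. Starting from $\varphi$, Araki's perturbation theory assigns to it an even KMS state and a relative partition function. Time-ordered expectations are defined by analytic continuation and satisfy (4.6) and (4.7); see [Ar], [ArM] and [BR, §5.4.1]. The dynamics of $H^{\rm ext}$ fixes $\mathfrak A(\Lambda_b)$ pointwise, so the KMS condition and evenness give the product structure. We use nothing else and treat both cases together.

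### 4.3. Integration of the Frozen Fermions

For a family $\mathcal C$ of clusters, let $H(\mathcal C)$ be $H^{\rm ext}$ plus all terms that meet $\Lambda_b$ and are supported in $F\cup\bigcup\mathcal C$. The remaining sites stay in the system, decoupled. Denote the corresponding expectation by $\langle\cdot\rangle_{\mathcal C}$ and the partition function by $Z(\mathcal C)$, normalized so that $Z(\emptyset)=1$. For $f\in\mathfrak B(A)$, let $f^{\mathcal C}$ be obtained by setting the fields outside $\bigcup\mathcal C$ to zero.

The terms meeting $\Lambda_b$ are of four kinds: the free Hamiltonian in $F$, the hopping $H^{FA}$ between $F$ and $A$, the terms $H^{AA}$ of $h$ inside $A$, and the interaction $UW_b$.

Let $\mathcal E:\mathfrak B(\mathbb Z^d)\to\mathfrak B(A)$ integrate the fields in $F$ by Wick's rule with covariance $g$. It is a contraction by (4.6). Completing the square gives, for polynomials $f$,
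$$
\mathcal E\big(e^{-\hat H^{FA}}f\big)=e^{S^{(2)}}\mathcal E(f^\sharp),\qquad
S^{(2)}=\iint\psi^+_A(\tau)\,h\,g(\tau-\tau')\,h\,\psi^-_A(\tau')\,d\tau\,d\tau'.\tag{4.9}
$$
Here $\sharp$ leaves the active fields unchanged and substitutes
$$
\psi_F^-\mapsto\psi_F^--g\,h\,\psi_A^-,\qquad\psi_F^+\mapsto\psi_F^+-\psi_A^+h\,g,
$$
with $g$ acting by convolution in time.

Thus a frozen field at $x$ acquires a sum of linear forms $l_y\in\mathfrak B(\{y\})$ with $y\in A$. Only entries of $g$ with one end next to $A$ occur in them. By the second bound in (4.3), $\|l_y\|\le C\ell^{2d+1}e^{-2|x-y|/\ell}$. Hence
$$
1+\sum_ye^{|x-y|/\ell}\|l_y\|\le K:=C\ell^{3d+1}.\tag{4.10}
$$
In particular $\mathcal V=U\hat W_b^\sharp$ has finite norm, and (4.9) extends to $f$ multiplied by $e^{-U\hat W_b}$.

For a finite set $Y$, let $\mathfrak t(Y)$ be the least number of edges of a connected graph on $\mathbb Z^d$ that contains $Y$, edges joining points at distance one. Write $\mathfrak t(M)=\mathfrak t(\operatorname{supp}M)$. Since $\mathfrak t(M)\le3\operatorname{diam}\operatorname{supp}M$, **(ED)** gives
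$$\sum_{M:\,x\in\operatorname{supp}M}|w_M|e^{\mathfrak t(M)/\ell}\le1.$$
Let $\mathcal E^T$ denote the cumulants of $\mathcal E$. For $0\le t\le1$ put
$$
\mathcal R_t(M,\tau)=\sum_{n\ge0}\frac{(-t)^n}{n!}\,\mathcal E^T\big(M^\sharp(\tau);\underbrace{\mathcal V;\dots;\mathcal V}_n\big).
$$

**Lemma 4.4.** *The series converges absolutely. It can be written as $\sum_Y\mathcal R_Y$ over finite sets $Y\supset\operatorname{supp}M$, with $\mathcal R_Y\in\mathfrak B(Y\cap A)$ even and*
$$
\sum_Y\|\mathcal R_Y\|e^{\mathfrak t(Y)/\ell}\le CK^4e^{\mathfrak t(M)/\ell}.\tag{4.11}
$$

*Proof.* Expand each $\mathcal V$ into monomials, and each substituted field into its frozen and active parts. We apply the Brydges–Battle–Federbush formula [Le, GM]. It expresses a cumulant of $n+1$ such vertices as a sum over trees on $\{0,\dots,n\}$, and over the ways to realize each edge as a contraction of two frozen fields, no field being used twice.

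Up to sign, each term is the product of the active fields, the entries of $g$ on the edges, and a probability average of determinants in the remaining frozen fields. In these determinants the entry for two fields at vertices $j,k$ is $\langle u_j,u_k\rangle$ times their covariance, where $u_0,\dots,u_n$ are unit vectors.

Such a determinant is a time-ordered expectation of operators of norm one in the free gas with one-particle operator $h_F\otimes1$. By (4.6) its modulus is at most one. This is the bound of [BP].

Assign to each term the set $Y$ of all sites occurring in it, before or after the substitution. Then $\mathfrak t(Y)$ is at most the sum of the $\mathfrak t(M_j)$, the lengths of the tree edges, and the distances $|x-y|$ of the substitutions.

At each vertex there are at most $4!$ ways to assign fields to the incident edges. By (4.10), the other fields of the vertex contribute at most $K^4$. Now sum over monomials and integrate over times, starting from the leaves. By (4.3), each vertex other than the root contributes at most
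$$24|U|K^4\alpha\le C/\ell.$$
There are $(n+1)^{n-1}\le e^nn!$ trees. The $n$-th order is therefore bounded by $24K^4e^{\mathfrak t(M)/\ell}(C/\ell)^n$, which is summable. ∎

The relation between moments and cumulants now gives
$$
\mathcal E\big(M^\sharp(\tau)e^{-t\mathcal V}\big)=\mathcal R_t(M,\tau)\,\mathcal E\big(e^{-t\mathcal V}\big).\tag{4.12}
$$
Summing over the terms of $\mathcal V$ yields a linear differential equation for $\mathcal E(e^{-t\mathcal V})$ with central coefficients. Define $S$ by removing the constant term from
$$
-\hat H^{AA}+S^{(2)}-U\sum_{M\text{ in }W_b}w_M\int_0^1\!\!\int_0^\beta\mathcal R_t(M,\tau)\,d\tau\,dt .
$$
Setting active fields to zero is a homomorphism that commutes with $\mathcal E$. Solving the differential equation and using (4.7) and (4.9), we obtain
$$
Z(\mathcal C)\langle fO\rangle_{\mathcal C}=\big\langle e^{S^{\mathcal C}}fO\big\rangle_0,\qquad f\in\mathfrak B(A),\ O\in\mathfrak A(A).\tag{4.13}
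$$

**Lemma 4.5.** *For every monomial $M$ supported in $F$ and every family $\mathcal C$,*
$$
|\langle M\rangle_{\mathcal C}-\langle M\rangle_\emptyset|\le CK^4e^{(\mathfrak t(M)-\operatorname{dist}(\operatorname{supp}M,A))/\ell}.
$$

*Proof.* By (4.12) and (4.13), $\langle M\rangle_{\mathcal C}=\langle\mathcal R_1(M,0)^{\mathcal C}\rangle_{\mathcal C}$. The constant term of $\mathcal R_1(M,0)$ is $\langle M\rangle_\emptyset$. All other terms come from sets $Y$ that meet $A$, for which $\mathfrak t(Y)\ge\operatorname{dist}(\operatorname{supp}M,A)$. Apply (4.6) and (4.11). ∎

**Remark 4.6.** Lemmas 4.4 and 4.5 use only (4.3), the bound on the hopping, and **(ED)** up to a constant factor.

We next sort $S$ by the clusters on which its fields sit. Let $S_B=S^{\{B\}}$. The remaining terms involve at least two clusters, so none of them comes from $H^{AA}$.

Each remaining term carries a set $Y$. For $S^{(2)}$ we take the two sites of its fields. Choose a root in $Y$, namely a site of the monomial $M$ or, for $S^{(2)}$, the first site. By (4.3) and (4.11), the terms with a given root have total norm at most $C\beta K^4$, even when weighted by $e^{\mathfrak t(Y)/\ell}$.

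Since $Y$ meets two clusters, $\mathfrak t(Y)>2r$. Let $\mathcal Y$ be the connected set of blocks met by a minimal graph for $Y$. This graph is traversed by a walk of $2\mathfrak t(Y)$ steps, and $r$ consecutive steps meet at most $3^d$ blocks. Thus $|\mathcal Y|\le3^{d+1}\mathfrak t(Y)/r$.

A *link* $\lambda$ is a family of at least two clusters together with a connected set of blocks $\mathcal Y(\lambda)$ that meets each of them. Collect in $S_\lambda$ the terms that involve exactly these clusters and have $\mathcal Y=\mathcal Y(\lambda)$. Then
$$S=\sum_BS_B+\sum_\lambda S_\lambda,$$
and $S^{\mathcal C}$ is obtained by keeping the terms all of whose clusters belong to $\mathcal C$. For small $U$ we have $C\beta K^4r^d\le N^2$. The choice of $r$ gives, for each $\mathcal Y$,
$$
\sum_{\lambda:\,\mathcal Y(\lambda)=\mathcal Y}\|S_\lambda\|\le C\beta K^4r^d|\mathcal Y|\,N^{-4|\mathcal Y|}\le|U|^{|\mathcal Y|}.\tag{4.14}
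$$

### 4.4. Almost Additivity of the Free Energy

Clusters of all sizes occur, and the total coupling of a large cluster to the others is not small. Since the terms $S_\lambda$ have no sign, (4.14) gives no lower bound on partition functions in that case. The following proposition supplies one.

**Proposition 4.7.** *For every finite cluster $B$ and every family $\mathcal C$ not containing it,*
$$
\big|\log Z(\mathcal C\cup\{B\})-\log Z(\mathcal C)-\log Z(\{B\})\big|\le|B|.
$$

*Proof.* Add a second copy of the fermions in $\Lambda_b$, without $H^{\rm ext}$. We must compare the partition functions of
$$
\mathbf H=H(\mathcal C\cup\{B\})^{(1)}+H(\emptyset)^{(2)}\qquad\text{and}\qquad\mathbf H'=H(\mathcal C)^{(1)}+H(\{B\})^{(2)}.
$$
Let $D$ be the union of the blocks of $B$ and the adjacent blocks. It contains $|D|\le(3r)^d|B|$ sites, and
$$\operatorname{dist}(B,D^c)>r,\qquad\operatorname{dist}(A\setminus B,D)>r.$$
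Call a term *crossing* if its support meets both $D$ and $D^c$.

First delete all crossing terms of diameter at least $r/2$. By **(ED)** and (4.8), this changes each logarithm of a partition function by at most $2\beta|D|e^{-mr/2}$. We keep the notation $\mathbf H,\mathbf H'$ for the resulting Hamiltonians. The remaining crossing terms lie at distance at least $r/2$ from $A$. Their sum $J$ over both copies is therefore the same whichever clusters are present.

Let $\rho_\theta$ be the inner automorphism that acts trivially outside $D$ and, at the sites of $D$, by
$$
c^{(1)}\mapsto\cos\theta\,c^{(1)}+\sin\theta\,c^{(2)},\qquad c^{(2)}\mapsto-\sin\theta\,c^{(1)}+\cos\theta\,c^{(2)}.
$$
Put $\mathbf H_\theta=\mathbf H-J+\rho_\theta(J)$. On even terms inside $D$, the map $\rho_{-\pi/2}$ exchanges the copies. Hence $\rho_{-\pi/2}(\mathbf H_{\pi/2})=\mathbf H'$, and by (4.8),
$$
\log Z_{\mathbf H'}-\log Z_{\mathbf H}=-\beta\int_0^{\pi/2}\langle\partial_\theta\rho_\theta(J)\rangle_{\mathbf H_\theta}\,d\theta.\tag{4.15}
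$$
Repeat the construction with no cluster present in either copy, and call the resulting family $\mathbf H_\theta^\emptyset$. Its two ends are unitarily equivalent, so the corresponding integral vanishes. We may therefore subtract it from (4.15).

Regard $\mathbf H_\theta$ as a system with $2q$ internal states. Its one-particle operator in $F$ is $h_F\oplus h_F$ conjugated by the rotation at the sites of $D\cap F$, because the free terms inside $D\cap F$ are rotation invariant. The norms of the blocks of its covariance are thus those of $g$, and (4.3) holds. Its interaction satisfies **(ED)** up to a constant factor.

By Remark 4.6, Lemma 4.5 compares $\mathbf H_\theta$ with $\mathbf H_\theta^\emptyset$. Summing over the monomials of $\partial_\theta\rho_\theta(J)$ gives
$$
\big|\langle\partial_\theta\rho_\theta(J)\rangle_{\mathbf H_\theta}-\langle\partial_\theta\rho_\theta(J)\rangle_{\mathbf H^\emptyset_\theta}\big|\le C|D|K^4e^{-r/(2\ell)}.
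$$
The total error, including the deleted terms, is at most $C\beta K^4r^de^{-r/(2\ell)}|B|\le|B|$. ∎

### 4.5. Proof of Theorem 3.1

Let $\mathcal C_1$ be the family of all clusters and $\mathcal C_2$ the family of finite ones. Then $\varphi=\langle\cdot\rangle_{\mathcal C_1}$. Let $B_0$ be the cluster containing $\Lambda_a$. For $O\in\mathfrak A(\Lambda_a)$ put
$$
\varphi_{a,b}(O)=\langle O\rangle_{\mathcal C_2}\ \text{ if }B_0\ne B_\infty,\qquad\varphi_{a,b}(O)=0\ \text{ otherwise}.
$$
This functional does not depend on $\varphi$. We estimate
$$\Delta=\varphi(OO')-\varphi_{a,b}(O)\varphi(O')$$
for $O,O'$ of norm at most one and of definite parity. Suppose first that $B_0\neq B_\infty$.

*Expansion.* Put $f_\lambda=e^{S_\lambda}-1$, so that $\|f_\lambda\|\le2\|S_\lambda\|$. By (4.13),
$$
Z(\mathcal C_1)Z(\mathcal C_2)\Delta=\langle e^{S^{\mathcal C_1}}OO'\rangle_0\langle e^{S^{\mathcal C_2}}\rangle_0-\langle e^{S^{\mathcal C_1}}O'\rangle_0\langle e^{S^{\mathcal C_2}}O\rangle_0 .
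$$
Expand $\prod_\lambda(1+f_\lambda)$ in both exponentials. This gives an absolutely convergent sum over pairs of finite sets of links.

For such a pair, let $\mathcal K$ be the smallest family of finite clusters that contains $B_0$ and has the following property: if a chosen link contains a member of $\mathcal K$, then all its finite clusters are in $\mathcal K$. Let $\mathcal L_1,\mathcal L_2$ be the links of the two sets that contain a member of $\mathcal K$.

Fix $\mathcal L_1,\mathcal L_2$ and sum over the other links, which are arbitrary links avoiding $\mathcal K$. The $i$-th exponential is then replaced by
$$
\Phi_i\,e^{S^{\mathcal C_i\setminus\mathcal K}},\qquad\Phi_i=\prod_{B\in\mathcal K}e^{S_B}\prod_{\lambda\in\mathcal L_i}f_\lambda .
$$

Suppose that no link of $\mathcal L_1$ contains $B_\infty$. Then the expectations factorize. The contribution is a factor depending only on $\mathcal K$, multiplied by
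$$\langle\Phi_1O\rangle_0\langle\Phi_2\rangle_0-\langle\Phi_1\rangle_0\langle\Phi_2O\rangle_0.$$
These contributions cancel under the exchange of $\mathcal L_1$ and $\mathcal L_2$.

In the other contributions, write $\prod f_\lambda$ as a superposition of products of fields. For each product, the expectation factorizes into one factor for each $B\in\mathcal K$ and one for the rest. By (4.13) and (4.6), these factors are bounded by $Z(\{B\})$ and $Z(\mathcal C_i\setminus\mathcal K)$. Repeated use of Proposition 4.7 gives
$$
Z(\mathcal C_i\setminus\mathcal K)\prod_{B\in\mathcal K}Z(\{B\})\le e^{|\mathcal K|}Z(\mathcal C_i),\qquad|\mathcal K|:=\sum_{B\in\mathcal K}|B|.
$$
Consequently
$$
|\Delta|\le2\sum_{\mathcal L_1,\mathcal L_2}e^{2|\mathcal K|}\prod_{i=1,2}\ \prod_{\lambda\in\mathcal L_i}2\|S_\lambda\|,\tag{4.16}
$$
where some link of $\mathcal L_1$ contains $B_\infty$.

*Summation.* To each term of (4.16) associate a set of blocks $\mathcal U$. It consists of the blocks of $\mathcal K$, all the sets $\mathcal Y(\lambda)$, and a chain of close blocks of $B_\infty$. The chain starts in one of the $\mathcal Y(\lambda)$ and stops at its first outer block.

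The set $\mathcal U$ is connected for closeness and contains the block of the origin and an outer block. Hence $|\mathcal U|\ge b/(2r)$. Let $\nu(\mathcal U)$ be its number of unmarked blocks. Finite clusters have no outer blocks. So by Lemma 4.3, the sets $\mathcal Y(\lambda)$ cover all unmarked blocks of $\mathcal U$, with at most
$$n_0=(2a/r+4)^d+1$$
exceptions, namely the inner blocks and the end of the chain.

Fix $\eta=\frac12e^{-6}5^{-d}$, and take $U$ so small that $|U|\le\eta^2$ and $p\le\eta$. Extracting $\eta^{|\mathcal Y(\lambda)|}$ from each link yields a factor at most $\eta^{\nu(\mathcal U)-n_0}$. There are at most $(5^de)^n$ sets of $n$ blocks that are connected for closeness and contain a given block. By (4.14), the remaining sum over links inside $\mathcal U$ is therefore at most
$$
\exp\Big(4\sum_{\mathcal Y\subset\mathcal U\text{ connected}}\eta^{|\mathcal Y|}\Big)\le e^{|\mathcal U|}.
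$$
We arrive at
$$
|\Delta|\le\Theta:=2\eta^{-n_0}\sum_{\mathcal U}e^{3|\mathcal U|}\eta^{\nu(\mathcal U)}.\tag{4.17}
$$
The sum runs over all finite sets that are connected for closeness, contain the block of the origin and have at least $b/(2r)$ blocks.

If $B_0=B_\infty$, a chain in this cluster from the origin to its first outer block is such a set, with $\nu\le n_0$. Then $\Theta\ge2$, and (4.17) holds as well.

By Lemma 4.3, $\mathbb E\,\eta^{\nu(\mathcal U)}\le(\eta+p)^{|\mathcal U|}\le(2\eta)^{|\mathcal U|}$. Hence
$$
\mathbb E\,\Theta\le2\eta^{-n_0}\sum_{n\ge b/(2r)}e^{-2n}\le3\eta^{-n_0}e^{-b/r}.\tag{4.18}
$$

*The limit.* Splitting $O$ and $O'$ into even and odd parts, we have shown that all $\varphi\in\mathcal G_b$ satisfy
$$|\varphi(OO')-\varphi_{a,b}(O)\varphi(O')|\le4\Theta\|O\|\|O'\|.$$
By (4.18), almost surely $\Theta\to0$ as $b\to\infty$, for every $a$. The restrictions of the sets $\mathcal G_b$ to $\mathfrak A(\Lambda_a)$ are nonempty, decrease, and have diameter at most $8\Theta$. Thus all sequences $\varphi_b\in\mathcal G_b$ have the same limit $\varphi_\omega$, and $\|\varphi_\omega-\varphi_{a,b}\|\le4\Theta$ on $\mathfrak A(\Lambda_a)$. This proves (3.1) and (3.2) with $\Theta_{a,b}=8\Theta$.

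As a limit of the Gibbs states of $H_{\Lambda_b}$, the state $\varphi_\omega$ is an even KMS state [BR, §5.3]. Any even KMS state belongs to every $\mathcal G_b$ and therefore equals $\varphi_\omega$. ∎

*Proof of Corollary 3.2.* Part (a) follows from uniqueness. For (b), consider $|\Lambda_b|^{-1}\mathbb E\log\operatorname{Tr}e^{-\beta H_{\Lambda_b}}$. Its derivatives in $\beta$ and $\mu$ are spatial averages of expected local energies and densities. These observables are uniformly approximable by strictly local ones. Theorem 3.1, applied around each site, shows that the derivatives converge uniformly in $(\beta,\mu)$. They are continuous, and the functions all equal $q\log2$ at $\beta=0$. The limit therefore exists and is continuously differentiable. ∎

## 5. The Ferromagnetic Phase

Both cases of Theorem 3.3 reduce to a dilute Ising model. Consider orthonormal, finitely supported orbitals $e_j$, each with two spin states, and the Hamiltonian
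$$
\sum_j\big(E_jn_j+u\,n_{j\uparrow}n_{j\downarrow}\big)-\sum_{\{j,k\}}J_{jk}\sigma_j\sigma_k,\qquad J_{jk}\ge0,\tag{5.1}
$$
with exponentially decaying couplings. Partition $\mathbb Z^d$ into boxes of side $R$.

**Lemma 5.1.** *There is $\eta_0=\eta_0(d)>0$ with the following property. Suppose that the boxes, independently and with probability at least $1-\eta_0$, each contain a selected orbital with $E_j\in[-2u/3,-u/3]$. Suppose that selected orbitals in neighbouring boxes satisfy $J_{jk}\ge J_0$. If $\beta u\geq1/\eta_0$ and $\beta J_0\ge1/\eta_0$, then (5.1) almost surely has at least two even KMS states.*

*Proof.* All terms of (5.1) commute, so it is a classical model. Fix $\sigma_j=1$ outside a large finite set. For a selected orbital, the probability that $\sigma_j=0$, given all other spins, is at most
$$
\tfrac12\big(e^{\beta E_j}+e^{-\beta(E_j+u)}\big)\le e^{-\beta u/3}.
$$
Thus the selected orbitals with $\sigma_j\ne0$ dominate independent site percolation with parameter $1-e^{-\beta u/3}$.

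Given all $|\sigma_j|$, the signs form a ferromagnetic Ising model. Its magnetization at $j$ is the probability that $j$ is connected to the boundary in the random cluster representation. That measure dominates independent bond percolation with parameters $\tanh\beta J_{jk}$ [Gr, Chs. 1 and 3].

Hence $\langle\sigma_j\rangle$ is at least the probability, given $\omega$, that $j$ lies in an infinite component of a site-bond percolation of boxes. When the disorder is included, this percolation is independent and has parameters close to one. As $d\ge2$, it almost surely has an infinite component.

For almost every $\omega$ there is therefore a $j$ with $\langle\sigma_j\rangle$ bounded away from zero, uniformly in the volume. A limit point of these states is an even KMS state, and reversing all spins gives a different one. ∎

*Proof of Theorem 3.3 (a).* Take $e_x=\delta_x$ and $E_x=V_x$. Here $u$ is a fixed multiple of $U$. A site has its energy in the required interval with probability $u/6$. Lemma 5.1 applies with $R=\lceil Cu^{-1/d}\rceil$ and $J_0=ue^{-2R}$. ∎

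*Proof of Theorem 3.3 (b).* For small $\varepsilon_0$, condition **(Loc)** holds with constants independent of $\varepsilon$ [AM]. By Fatou's lemma it also holds at $z=0$. We suppress the spin index. Let $u=c_0U$ with a small constant $c_0$, and choose $n=\lceil CL\rceil$ so that $e^{-mn/2}\le u$.

Let $Q$ be the box of radius $n$ around a site $x$, and put
$$
\tilde e=\delta_x-G_{Q\setminus\{x\}}(0)\,1_{Q\setminus\{x\}}h\delta_x,\qquad\Sigma=\varepsilon\sum_{y\sim x}\tilde e(y).
$$
Then $h_Q\tilde e=(V_x+\Sigma)\delta_x$, and neither $\tilde e$ nor $\Sigma$ depends on $V_x$. By **(Loc)**,
$$
\mathbb E\Big(\sum_{y\ne x}|\tilde e(y)|e^{m|x-y|}\Big)^s\le C|\varepsilon|^s .
$$
If $\varepsilon_0$ is small, the sum is at most one with probability at least $1/2$. On this event $|\Sigma|\le1/2$ and $1\le\|\tilde e\|^2\le2$.

The normalized vector $e=\tilde e/\|\tilde e\|$ has energy $E=\langle e,he\rangle=(V_x+\Sigma)/\|\tilde e\|^2$. With conditional probability at least $u/6$, this lies in $[-2u/3,-u/3]$. We then call $x$ *successful*. In that case $\chi=(h-E)e$ is orthogonal to $e$, is supported within distance $n+1$ of $x$, and satisfies
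$$
\sum_y|\chi(y)|e^{m|x-y|/2}\le Cu+Ce^{-mn/2}\le Cu .
$$

Take $R=\lceil Cnu^{-1/d}\rceil$. Each box of side $R$ contains a large multiple of $1/u$ disjoint boxes of radius $n+1$. Their centres are successful independently, each with probability at least $u/12$. So with probability at least $1-\eta_0$ one of them is successful. Select the first, and denote its vectors by $e_j$ and $\chi_j$. Define
$$
UW=\sum_j\Big(u\,n_{j\uparrow}n_{j\downarrow}-d\Gamma\big(|\chi_j\rangle\langle e_j|+|e_j\rangle\langle\chi_j|\big)\Big)-ue^{-mR}\sum_{j\sim k}\sigma_j\sigma_k .
$$
Here $d\Gamma$ is the second quantization for both spin directions, and $j\sim k$ means that the two boxes are neighbours.

The bounds on $e_j$ and $\chi_j$ show that $W$ satisfies **(ED)** with rate $m/2$ if $c_0$ is small. It conserves the particle number. Since the vectors are real, it is invariant under time reversal.

The one-body term makes each $e_j$ an exact eigenvector with eigenvalue $E_j$. The full Hamiltonian is therefore the sum of (5.1) and a free Hamiltonian on the orthogonal complement of the $e_j$. Lemma 5.1 applies with $J_0=ue^{-mR}$ once $\log\beta\ge CU^{-1/d}L$. Taking products with the KMS state of the free part gives two even KMS states of the whole system. ∎
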